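\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\n}{\mathcal N}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}

\title[Spherical means over distance-regular graphs]{Universal maximal inequalities for noncommutative spherical means over distance-regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

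\begin{abstract}
We prove that the spherical maximal operator of every finite distance-regular graph of valency at least three is bounded on $L_p$, $p>1$, with a constant depending only on $p$. The inequality holds for operator-valued functions, and is new also for scalar ones. Thus the dimension-free estimates known for $\Z_{m+1}^d$ require neither a group nor a product structure, and cycles are the only distance-regular graphs on which they fail. We deduce maximal inequalities for actions on von Neumann algebras and give examples.
\end{abstract}

\maketitle

\section{Introduction}

Stein \cite{St} discovered that the Hardy--Littlewood maximal operator of Euclidean balls in $\R^d$ satisfies $L_p$ estimates, $p>1$, that do not deteriorate as $d$ grows. His proof goes through the maximal function over spheres. Bourgain \cite{Bou} and Carbery \cite{Car} obtained such estimates for all symmetric convex bodies when $p>3/2$.

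The same question can be asked on a finite connected graph with vertex set $V$ and path metric $\partial$. Its spherical means are
\begin{equation}\label{def}
T_if(x)=\frac1{|\{y:\partial(x,y)=i\}|}\sum_{\partial(x,y)=i}f(y).
\end{equation}
Harrow, Kolla and Schulman \cite{HKS} bounded $\sup_i|T_if|$ on $L_2$ of the hypercube, uniformly in the dimension. Krause \cite{Kr} reached all $p>1$. Greenblatt, Kolla and Krause \cite{GKK} treated $\Z_{m+1}^d$ with the Hamming metric, with constants depending on $p$ and $m$. The last two papers use the method of Nevo and Stein \cite{NS} for free groups. Dimension-free estimates have recently been obtained for Euclidean balls in $\Z^d$ \cite{HNW,JS}, and for Euclidean spheres in $\Z^d$ when $p\ge2$ \cite{HNW}. Neither a product structure nor a group structure is enough for such results. Greenblatt \cite{Gr} found exponential growth on Cartesian powers of finite trees, and Naor and Tao \cite{NT} gave counterexamples among invariant metrics on abelian groups.

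Noncommutative maximal inequalities in $L_p$ go back to Junge \cite{J}, Junge and Xu \cite{JX}, and Mei \cite{Mei}. Hong, Wang and Wang \cite{HWW} proved the operator-valued Bourgain--Carbery theorem. Our starting point is the work of Gao and Xu \cite{GX}, who proved the operator-valued form of the theorem of \cite{GKK}.

The aim of this paper is to show that the inequality on $\Z_{m+1}^d$ follows from the combinatorial regularity of its spheres alone. A finite connected graph of diameter $d\ge1$ is \emph{distance-regular} if there are numbers $b_i,c_i$, $0\le i\le d$, with the following property. Whenever $\partial(x,y)=i$, the vertex $y$ has exactly $b_i$ neighbours at distance $i+1$ from $x$ and exactly $c_i$ neighbours at distance $i-1$ from $x$. The \emph{valency} is $k=b_0$. These graphs are the finite counterparts of two-point homogeneous spaces, although no symmetry is required of them. They include the Hamming, Johnson, Grassmann, dual polar and Odd graphs and the graphs of bilinear forms. They have not been classified, even for large diameter; see \cite{BCN,DKT}.

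Let $\M$ be a semifinite von Neumann algebra and $\n=\ell_\infty(V)\overline\otimes\M$. The maximal norms below are recalled in Section 2.

\begin{thm}\label{main}
For every $1<p<\infty$ there is a constant $C_p$, depending only on $p$, such that for every finite distance-regular graph of valency at least $3$ and every $f\in L_p(\n)$,
$$\|(T_if)_{0\le i\le d}\|_{L_p(\n;\ell_\infty)}\le C_p\|f\|_p .$$
In particular, $\|\sup_i|T_if|\|_{\ell_p(V)}\le C_p\|f\|_{\ell_p(V)}$ for scalar functions.
\end{thm}

\begin{remark}
Both hypotheses are needed. The graphs of valency $2$ are the cycles, where a point mass $f$ has $\sup_iT_if\ge1/2$ everywhere. At $p=1$, even a uniform weak type estimate fails on hypercubes \cite{Kr}. We make no attempt to optimize $C_p$. By convexity, the theorem also holds for averages over balls.
\end{remark}

The proofs for Hamming graphs rest on explicit estimates for Krawtchouk polynomials. For a general distance-regular graph there is no formula for the multipliers of $T_i$. The numbers $b_i,c_i$ are also not known to vary smoothly, so the higher differences in $i$ used in \cite{NS} are unavailable. We argue instead in three steps.
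\begin{enumerate}
\item The multipliers decay on a short interval of radii near the origin. Positive definiteness carries this decay to the other radii.
\item After a local regularization, the spherical means at a scale $h$ are within $h^{-1/5}$ of heat operators, or of heat operators composed with $T_d$.
\item Up to an arbitrarily high negative power of $h$, the errors in (2) span a space whose dimension is an arbitrarily small power of $h$. An Auerbach basis of this space reduces their maximal function to a few single operators.
\end{enumerate}
Approximating multipliers to high order and then interpolating is also the strategy of \cite{HNW}, where the approximants are explicit combinations of Gaussians.

Theorem \ref{main} transfers to actions. Let a finite group $G$ act on the graph by automorphisms, transitively on $V$. Fix $o\in V$ and put $\Omega_i=\{g\in G:\partial(o,go)=i\}$. For an action $\alpha$ of $G$ on $\M$ by trace-preserving automorphisms, set
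$$M_ix=\frac1{|\Omega_i|}\sum_{g\in\Omega_i}\alpha_gx .$$

\begin{thm}\label{action}
Suppose that the graph is distance-regular of valency at least $3$, and let $x\in L_p(\M)$. Then
\begin{align*}
\|(M_ix)_{0\le i\le d}\|_{L_p(\M;\ell_\infty)}&\le C_p\|x\|_p,\qquad 1<p<\infty,\\
\|(M_ix)_{0\le i\le d}\|_{L_p(\M;\ell^c_\infty)}&\le \sqrt{C_{p/2}}\,\|x\|_p,\qquad 2<p<\infty,
\end{align*}
where $C_p$ depends only on $p$.
\end{thm}

Section 2 contains background and elementary estimates. Step (1) occupies Section 3, and Section 4 completes the proof of Theorem \ref{main}. Section 5 proves Theorem \ref{action}. Section 6 gives examples, and shows as a by-product that the random walks on these graphs have cutoff as $d\to\infty$. A combinatorial lemma is proved in the appendix.

\section{Preliminaries}

\subsection{Vector-valued noncommutative $L_p$-spaces}
Fix a normal semifinite faithful trace on $\M$ and use counting measure on $V$, so that $L_p(\n)=\ell_p(V;L_p(\M))$. For a family $(x_i)$ in $L_p(\M)$, one defines
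$$\|(x_i)\|_{L_p(\M;\ell_\infty)}=\inf\Big\{\|a\|_{2p}\sup_i\|y_i\|_\infty\|b\|_{2p}:x_i=ay_ib\Big\}.$$
For $p\ge2$, the norm of $L_p(\M;\ell_\infty^c)$ is $\|(x_i^*x_i)\|_{L_{p/2}(\M;\ell_\infty)}^{1/2}$. We use the following facts from \cite{J,JX}.
\begin{itemize}
\item For a positive family, the norm is the infimum of $\|a\|_p$ over all $a$ with $x_i\le a$ for every $i$. In particular, it is monotone on positive families.
\item The norm is subadditive under partitions of the index set, and is at most $\sum_i\|x_i\|_p$.
\item For scalars $|\beta_i|\le1$, the family $(\beta_ix)_i$ has norm at most $\|x\|_p$.
\end{itemize}

\subsection{Distance-regular graphs}
From now on the graph is distance-regular with $k\ge3$. The standard facts below are in \cite[Section 4.1]{BCN}. We have $c_0=b_d=0$, and
\begin{equation}\label{mono}
b_0\ge b_1\ge\dots\ge b_d,\qquad c_0\le c_1\le\dots\le c_d,\qquad c_i\le b_j\ \text{ if }i+j\le d.
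\end{equation}
Put $d_0=\lfloor d/7\rfloor$. The hypothesis $k\ge3$ enters only through the next lemma, proved in the appendix.

\begin{lemma}\label{growth}
For $0\le r\le d_0$, we have $b_r\ge2c_r$ and $b_r\ge k/(2r+1)$.
\end{lemma}

Let $\pi_i$ be the proportion of vertices in a sphere of radius $i$. Then $\pi_ib_i=\pi_{i+1}c_{i+1}$. For functions on $\{0,\dots,d\}$, put
$$Qg(i)=b_i(g(i+1)-g(i))+c_i(g(i-1)-g(i)).$$
Matrices on $V$ whose entries depend only on the distance form a commutative algebra, generated by the Laplacian $L=k(I-T_1)$. Let $\Sigma$ be the spectrum of $L$, let $m(\lambda)$ be the multiplicity of $\lambda\in\Sigma$, and let $\lambda_1$ be the least positive eigenvalue.

Write $T_i=u_i(L)$. For fixed $\lambda\in\Sigma$ we abbreviate $u_i(\lambda)$ to $u_i$ or $u(i)$. Then $u_0=1$ and $Qu=-\lambda u$. The functions $\sqrt{m(\lambda)}\,u$, $\lambda\in\Sigma$, form an orthonormal basis of $\ell_2(\pi)$. For each $\lambda$ there are unit vectors $\xi(x)$ in a Euclidean space with
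\begin{equation}\label{gram}
\langle\xi(x),\xi(y)\rangle=u(\partial(x,y)),\qquad x,y\in V.
\end{equation}
In particular $|u_i|\le1$.

\subsection{Heat operators}
The operators $H_s=e^{-sL}$ form a symmetric Markov semigroup on $\n$. The maximal theorem of Junge and Xu for such semigroups gives the following.

\begin{thm}[{\cite[Section 5]{JX}}]\label{heat}
For $1<p<\infty$, we have $\|(H_sf)_{s>0}\|_{L_p(\n;\ell_\infty)}\le C_p\|f\|_p$, with $C_p$ depending only on $p$.
\end{thm}

The distance from a fixed vertex to the random walk with transition matrices $H_s$ is the birth-and-death chain $X_s$ with generator $Q$. We write $\PP_r,\E_r$ when $X_0=r$. Let $p_s(r,l)$ be its transition probabilities, $\zeta_l$ its hitting time of $l$, and $N_s$ its number of jumps up to time $s$. Note that $\E_ru(X_s)=e^{-\lambda s}u_r$. Define
$$\Delta_i=\frac{\pi_0+\dots+\pi_i}{\pi_ib_i},\quad t_l=\sum_{i<l}\Delta_i,\qquad
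\tilde\Delta_i=\frac{\pi_i+\dots+\pi_d}{\pi_ic_i},\quad \tilde t_l=\sum_{i>l}\tilde\Delta_i .$$
Then $b_i\Delta_i-c_i\Delta_{i-1}=1$, that is, $Qt=1$ on $\{0,\dots,d-1\}$. Optional stopping gives
\begin{equation}\label{hit}
\E_0\zeta_l=t_l,\quad \PP_0(\zeta_l\le s)\le s/t_l,\qquad
\E_d\zeta_l=\tilde t_l,\quad \PP_d(\zeta_l\le s)\le s/\tilde t_l .
\end{equation}
We put $\rho_l=\min(t_l,\tilde t_l)$, and $\rho_l=0$ for $l\notin\{0,\dots,d\}$.

By induction and \eqref{mono}, $\Delta_i$ is nondecreasing. Hence $(b_i-c_i)\Delta_i\le1$, and symmetrically $(c_i-b_i)\tilde\Delta_i\le1$. Lemma \ref{growth} now yields
\begin{equation}\label{step}
\frac1k\le\Delta_r\le\frac2{b_r}\le\frac{4r+2}k,\qquad (b_r+c_r)\Delta_r\le3\qquad(r\le d_0).
\end{equation}

\begin{lemma}\label{spherical}
Let $\lambda\in\Sigma$.
\begin{itemize}
\item[(i)] For $1\le n\le d$, we have $|u_i-u_l|\le(1+|i-l|/n)\sqrt{2\lambda t_n}$.
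\item[(ii)] If $d_0\ge6$, then $\lambda_1\ge1/(200\,t_{d_0})$.
\item[(iii)] We have $u_i=\sum_j e_j(i)(-\lambda)^j=u_d\sum_j\tilde e_j(i)(-\lambda)^j$, with coefficients independent of $\lambda$ satisfying $0\le e_j(i)\le t_i^j/j!$ and $0\le\tilde e_j(i)\le\tilde t_i^{\,j}/j!$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar g(i)$ denote the $\pi$-average of $g$ over $\{0,\dots,i\}$. Summing $Qu=-\lambda u$ against $\pi$ gives
\begin{equation}\label{volterra}
u_i=1-\lambda\sum_{l<i}\Delta_l\,\bar u(l).
\end{equation}
Thus $1-u_i\le\lambda t_i$, and $|\xi(x)-\xi(y)|^2\le2\lambda t_n$ whenever $\partial(x,y)\le n$. On a geodesic $x_0,\dots,x_d$ we have $|u_i-u_l|\le|\xi(x_i)-\xi(x_l)|$ by \eqref{gram}. Cutting the geodesic into pieces of length at most $n$ proves (i).

If $\lambda\ne0$, then $\sum_l\pi_lu_l=0$, so some $u_l$ is negative. Since $d\le8d_0$, part (i) gives $1\le9\sqrt{2\lambda t_{d_0}}$, which proves (ii).

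Iterating \eqref{volterra} gives a finite expansion with $e_0=1$ and $e_{j+1}(i)=\sum_{l<i}\Delta_l\bar e_j(l)$. The bound follows by induction from $\sum_{l<i}\Delta_lt_l^j\le t_i^{j+1}/(j+1)$. Summing from $d$ instead of $0$ gives the second expansion.
\end{proof}

\begin{lemma}\label{chain}
Let $s\ge0$ and $0\le r,l\le d$.
\begin{itemize}
\item[(i)] For $1\le h\le d_0$, we have $\E_rN_s\le h+4b_hs$.
\item[(ii)] If $X,X'$ are independent copies started at $r$ and $\zeta\le s$ is a stopping time, then $\E(X_\zeta-X'_\zeta)^2\le2\E_rN_s$.
\item[(iii)] The increments of $r\mapsto\E_rX_s$ lie in $[0,1]$. For $r_-\le r_+$,
$$\sum_{r=r_-}^{r_+}p_s(r,l)\ge1-\PP_{r_-}(X_s>l)-\PP_{r_+}(X_s<l).$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $F(i)=\min(i,h,d-i)$. We claim that $b_i+c_i\le QF(i)+4b_h$. For $i<h$, we have $QF(i)=b_i-c_i$ and $c_i\le b_h$. For $i>d-h$, we have $QF(i)=c_i-b_i$ and $b_i\le b_h$. For the other $i$, both $b_i$ and $c_i$ are at most $b_h$, and $QF(i)\ge-b_i-c_i$. This proves the claim. Integrate it along the chain.

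(ii) The generator of the pair, applied to $(i-j)^2$, gives
$$2(i-j)\big((b_i-c_i)-(b_j-c_j)\big)+(b_i+c_i)+(b_j+c_j).$$
The first term is nonpositive by \eqref{mono}. Apply Dynkin's formula.

(iii) Take two independent Poisson processes of rate $k$, with marks uniform in $[0,k]$. A particle at $i$ moves up at a point of the first process with mark below $b_i$. It moves down at a point of the second with mark below $c_i$. This constructs chains $X^r$ from all starting points $r$ at once. By \eqref{mono}, $X_s^{r+1}-X_s^r\in\{0,1\}$ at all times. In particular, if $X_s^{r_-}\le l\le X_s^{r_+}$, then $X_s^r=l$ for some $r\in[r_-,r_+]$. Both assertions follow.
\end{proof}

\section{The regularized spherical operators}

In this section and the next, fix $0<\eps\le1/200$ and an integer $\kappa\ge1$. They will be chosen in terms of $p$. Constants $C,c>0$ depend at most on $\eps$ and $\kappa$. For $0<\tau\le t_{d_0}$, set
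$$h=h(\tau)=\max\{r:t_r\le\tau\},\qquad R=h^\eps .$$
We call $\tau$ \emph{admissible} if $h\ge h_0$, where $h_0$ is a sufficiently large integer depending only on $\eps$ and $\kappa$.

Since $h/k\le t_h\le\tau<(h+1)\Delta_h$, the bounds \eqref{step} give $b_h\tau\le4h$. Together with Lemma \ref{chain}(i), this yields
\begin{equation}\label{scale}
h\le k\tau\le12h^2,\qquad \E_rN_s\le17h\max(1,s/\tau).
\end{equation}
Also $t_n\le n\tau/h$ for $n\le h$. Lemma \ref{spherical}(i) with $n=\lceil\sqrt h\rceil$ therefore gives
\begin{equation}\label{holder}
|u_i-u_l|\le2\sqrt{\lambda\tau}\,h^{-1/4}\big(1+|i-l|/\sqrt h\big).
\end{equation}
For $a>0$, let
$$I(a)=\{i:\rho_l\ge4a\text{ whenever }|l-i|\le2\kappa\}.$$
Given $\tau$, call $\lambda\in\Sigma$ \emph{high} if $\lambda\tau\ge R^{13}$, and \emph{low} otherwise.

\begin{prop}\label{regular}
Let $\tau$ be admissible and $i\in I(\tau)$. There is a convex combination $S_i=\sigma_i(L)$ of the operators $T_l$, $|l-i|\le2\kappa$, in which $T_i$ has weight at least $c$, such that
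$$|\sigma_i(\lambda)|\le CR^{-\kappa}\qquad\text{for every high }\lambda .$$
\end{prop}

Some regularization is necessary, since $u_i(2k)=(-1)^i$ on a bipartite graph. The proof needs three lemmas. The first is a discrete energy estimate in the spirit of the Sonine--P\'olya theorem.

\begin{lemma}\label{energy}
Let $\bb_0\ge\dots\ge\bb_n>0$, $0\le\cc_0\le\dots\le\cc_n$ and $q_l=\bb_l+\cc_l$. Let $0<\gamma<1$, $\lambda>0$ and $y_{-1},\dots,y_{n+1}\in[-1,1]$. Suppose that for $0\le l\le n$,
$$\bb_l-\cc_l\ge\gamma q_l,\qquad\lambda\le2(1-\gamma)q_l,\qquad
\bb_l(y_{l+1}-y_l)+\cc_l(y_{l-1}-y_l)=-\lambda y_l .$$
Then
$$y_n^2+y_{n+1}^2\le\frac{8q_0}{\gamma\lambda}\exp\Big(\frac4\gamma-\frac{\gamma^3\lambda}{72}\sum_{l=0}^n\frac1{q_l}\Big).$$
\end{lemma}

\begin{proof}
For $n\le1$ the right side exceeds $2$, so let $n\ge2$. With $z_l=y_{l+1}-y_{l-1}$, the recurrence can be written in the two forms
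\begin{equation}\label{forms}
q_l(y_{l+1}-y_l)+\lambda y_l=\cc_lz_l,\qquad q_l(y_{l-1}-y_l)+\lambda y_l=-\bb_lz_l .
\end{equation}
Put $w_l=y_{l+1}-y_l$ and
$$F_l=q_lw_l^2+2\lambda y_ly_{l+1}=\Big(q_l-\frac\lambda2\Big)w_l^2+\frac\lambda2(y_l+y_{l+1})^2 .$$
Then $F_l\ge\gamma q_lw_l^2$, $F_l\ge\gamma\lambda(y_l^2+y_{l+1}^2)$ and $F_0\le8q_0$. Adding the identities \eqref{forms} and multiplying by $z_l$ gives
$$F_l+(\bb_l-\cc_l)z_l^2=F_{l-1}+(q_l-q_{l-1})w_{l-1}^2 .$$
Set $\eta_l=(\cc_{l+1}-\cc_l)/(\gamma\bb_n)$, so that $\sum_l\eta_l\le1/\gamma$. We obtain
\begin{equation}\label{dissip}
F_l+\gamma q_lz_l^2\le(1+\eta_{l-1})F_{l-1}.
\end{equation}

Let $1\le l\le n-1$ and $G_l=q_lz_l^2+q_{l+1}z_{l+1}^2$. The first identity in \eqref{forms} at $l$ and the second at $l+1$ give
$$(q_l+q_{l+1}-\lambda)w_l=\cc_lz_l+\bb_{l+1}z_{l+1}.$$
The factor on the left is at least $\gamma(q_l+q_{l+1})$, so Cauchy--Schwarz gives $q_lw_l^2\le G_l/\gamma^2$. The first identity in \eqref{forms} then gives $\lambda^2y_l^2\le4q_lG_l/\gamma^2$. Hence
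$$F_l\le(q_l+\lambda)w_l^2+3\lambda y_l^2\le\frac{18q_l}{\gamma^2\lambda}G_l .$$
By \eqref{dissip}, we have $F_{l+1}\le(1+\eta_l)F_l$ and $F_{l+1}+\gamma G_l\le(1+\eta_l)(1+\eta_{l-1})F_{l-1}$. Combining these three estimates,
$$F_{l+1}\le\exp\Big(2\eta_l+\eta_{l-1}-\frac{\gamma^3\lambda}{36q_l}\Big)F_{l-1}.$$
Iterate along the even and the odd indices, and multiply. Since $F_n\le e^{1/\gamma}F_{n-1}$ and $F_1\le e^{1/\gamma}F_0$, we get
$$F_n^2\le F_0^2\exp\Big(\frac5\gamma-\frac{\gamma^3\lambda}{36}\sum_{l=1}^{n-1}\frac1{q_l}\Big).$$
The two missing terms of the sum satisfy $\lambda/q_l\le2$, and the lemma follows.
\end{proof}

The second lemma carries smallness of $u$ from the radii visited by the walk to more distant radii.

\begin{lemma}\label{transfer}
Let $\tau$ be admissible, $0<s\le R\tau$ and $\rho_l\ge4s$. Then for every $\lambda\in\Sigma$,
$$|u_l|\le h^2\big(\E_0|u(X_{2s})|\big)^{1/2}.$$
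\end{lemma}

\begin{proof}
Let $a=\lceil68Rh\rceil$, $r_-=\max(0,l-a)$ and $r_+=\min(d,l+a)$. Then $\PP_{r_-}(X_s>l)\le1/4$. This follows from \eqref{hit} if $r_-=0$, and from \eqref{scale} and Markov's inequality otherwise. Similarly $\PP_{r_+}(X_s<l)\le1/4$. By Lemma \ref{chain}(iii), some $r$ satisfies
$$p_s(r,l)\ge\frac1{2(2a+1)}\ge h^{-2}.$$
Take vertices $x,y$ at distance $r$. Let $Y,Y'$ be the positions at time $s$ of two independent walks started at $y$, and put
$$Z=\E\big[\mathbf 1_{\{\partial(x,Y)=l\}}\,\xi(Y)\big].$$
By \eqref{gram}, $\langle\xi(x),Z\rangle=p_s(r,l)u_l$ and $|Z|^2\le\E|u(\partial(Y,Y'))|$. Let $U$ be the matrix with entries $|u(\partial(\cdot,\cdot))|$. It commutes with $H_s$, so
$$\E|u(\partial(Y,Y'))|=(H_sUH_s)(y,y)=(H_{2s}U)(y,y)=\E_0|u(X_{2s})|.$$
Cauchy--Schwarz completes the proof.
\end{proof}

\begin{lemma}\label{decay}
Let $\tau$ be admissible. There is $\Lambda>0$ such that every $l$ with $\rho_l\ge4\tau$ satisfies $b_l\le\Lambda/2$ and
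$$|u_l(\lambda)|\le e^{-R}\qquad\text{for all high $\lambda$ with }|\lambda/\Lambda-1|\ge2/R.$$
\end{lemma}

\begin{proof}
\emph{Step 1: choice of an interval.} There is $n\le h$ with
\begin{equation}\label{choice}
t_n\ge\frac{\tau}{36R^6},\qquad \Delta_n\le\frac{t_n}{R^6}.
\end{equation}
Indeed, if $k\tau\ge12R^6h$, take $n=h$. Then $\Delta_h\le6h/k\le\tau/(2R^6)$ and $t_h>\tau-\Delta_h\ge\tau/2$. Otherwise take $n=\lfloor h/2\rfloor$. Then $t_n\ge h/(3k)\ge\tau/(36R^6)$, and $\Delta_n\le2\tau/h\le t_n/R^6$ because $h\ge72R^{12}$.

On $\{0,\dots,n\}$, the sequences $b_l\in[k/(2h+1),k]$ and $1+c_l/b_l\in[1,3/2]$ are monotone. We can therefore divide this set into at most $CR\log h\le R^2$ intervals, on each of which both sequences vary by a factor of at most $1+1/(3R)$. By \eqref{choice}, one of these intervals $K=[r_1,r_2]$ has
$$\ell:=t_{r_2}-t_{r_1}\ge\frac{t_n}{2R^2}\ge\frac{\tau}{72R^8}.$$
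Let $\Lambda=2\max_{l\in K}(b_l+c_l)$. Then
$$(1-1/R)\Lambda\le2(b_l+c_l)\le\Lambda\qquad(l\in K).$$
If $\rho_l\ge4\tau$, then $l>r_1$, so $b_l\le\Lambda/2$. Put
$$s=(t_{r_1}+t_{r_2})/4,\qquad K'=\{l:|t_l-2s|\le\ell/4\}\subset K.$$

\emph{Step 2: the walk is in $K'$ at time $2s$.} Let $l\le n$ and $|\beta|\Delta_n\le1$. From $e^x-1\le x+x^2$ for $|x|\le1$, the identity $Qt=1$ and \eqref{step}, we get
$$Q(e^{\beta t})(l)\le(\beta+3\beta^2\Delta_n)e^{\beta t_l}.$$
Stop the chain at time $2s$, or at the first time $v$ with $|t_{X_v}-v|>\ell/4$ if that is earlier. Before it is stopped, it stays in $[0,r_2]$. Hence the stopped process $\exp(\beta(t_{X_v}-v)-3\beta^2\Delta_nv)$ is a supermartingale. Take $\beta=\pm\ell/(24\Delta_nt_n)$. Since $2s\le t_n$, we obtain
\begin{equation}\label{conc}
\PP_0(X_{2s}\notin K')\le2\exp\Big(-\frac{\ell^2}{192\Delta_nt_n}\Big)\le2e^{-cR^2}.
\end{equation}

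\emph{Step 3: $u$ is small on $K'$.} Let $l\in K'$ and let $\lambda$ be high. Suppose first that $\lambda\le(1-2/R)\Lambda$. Lemma \ref{energy} applies on $[r_1,l]$ with $\gamma=1/R$. By \eqref{step}, $\sum_{j=r_1}^l(b_j+c_j)^{-1}\ge\ell/12$. Since $\lambda\ell\ge R^5/72$ and $kR/\lambda\le12h^2$,
$$u_l^2\le96h^2\exp(4R-cR^2).$$
Suppose next that $\lambda\ge(1+2/R)\Lambda$. The equation $Qu=-\lambda u$ gives
$$(1+4/R)|u_j|\le\max_{|j'-j|=1}|u_{j'}|\qquad(j\in K).$$
The distance from $l$ to either end of $K$ is at least $\ell/(4\Delta_n)\ge R^4/8$. Thus $|u_l|\le e^{-cR^3}$.

In both cases \eqref{conc} gives $\E_0|u(X_{2s})|\le e^{-3R}$ when $h_0$ is large. Since $s\le\tau$, Lemma \ref{transfer} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Let $\Lambda$ be given by Lemma \ref{decay}. Only the set $W$ of high eigenvalues with $|\lambda/\Lambda-1|<2/R$ remains to be treated. Put $\Lambda'=(1+2/R)\Lambda$. Call a radius $l$ with $\rho_l\ge4\tau$ \emph{slow} if $b_l+c_l\le\Lambda'$, and \emph{fast} otherwise. Such radii satisfy $0<l<d$.

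We claim that
\begin{equation}\label{fast}
|u_{l-1}|,\ |u_l|,\ |u_{l+1}|\le e^{-R}\qquad\text{if $l$ is fast and }\lambda\in W.
\end{equation}
For every $j\ge l$, we have $b_j\le\Lambda/2$ and $c_j\ge(1/2+2/R)\Lambda$. It follows that
$$c_j-b_j\ge(b_j+c_j)/R,\qquad\lambda\le2(1-1/R)(b_j+c_j).$$
Since $(c_j-b_j)\tilde\Delta_j\le1$, we also have $\sum_{j>l}(b_j+c_j)^{-1}\ge\tilde t_l/R\ge4\tau/R$. Apply Lemma \ref{energy} to $y_j=u_{d-j}$, $\bb_j=c_{d-j}$ and $\cc_j=b_{d-j}$, with $\gamma=1/R$, for $n=d-l-1$ and $n=d-l$. The squares of the three numbers in \eqref{fast} are then at most $96h^2\exp(4R-R^9/18)$. This proves the claim.

Define the rows of a nonnegative tridiagonal matrix $P$ as follows. If $l$ is slow, row $l$ is that of $I+Q/\Lambda'$. If $l$ is fast, put $P(l,l')=1$ for $|l'-l|\le1$. Every row sum is at most $3$. For $|l-i|\le\kappa$, the sum of column $l$ is at least $1$. This is clear if one of $l-1,l,l+1$ is fast. Otherwise the sum equals
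$$1+\frac{(b_{l-1}-b_l)+(c_{l+1}-c_l)}{\Lambda'}\ge1 .$$
Set
$$\omega_{l'}=\sum_{|l-i|\le\kappa}P^\kappa(l,l').$$
Only rows within $2\kappa$ of $i$ are involved, and $\omega$ is supported in $|l'-i|\le2\kappa$. The bounds on the row and column sums give
$$1\le\omega_i\le\sum_l\omega_l\le(2\kappa+1)3^\kappa.$$
Let $S_i=\sum_l\omega_lT_l/\sum_l\omega_l$.

For high $\lambda\notin W$, Lemma \ref{decay} gives $|\sigma_i(\lambda)|\le e^{-R}$. Let $\lambda\in W$. Then $Pu=(1-\lambda/\Lambda')u$ at slow radii. By \eqref{fast}, the same identity holds at fast radii up to an error of $4e^{-R}$. Since $|1-\lambda/\Lambda'|\le4/R$, iterating $\kappa$ times gives
$$|\sigma_i(\lambda)|\le C\big((4/R)^\kappa+e^{-R}\big)\le CR^{-\kappa}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $1<p<\infty$ and put $\theta=2\min(1/p,1-1/p)$. We begin with a maximal estimate for families of multipliers that lie close to a space of small dimension.

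\begin{lemma}\label{auerbach}
Let $A_i=a_i(L)$, $i\in J$, be finitely many real matrices with absolute row sums at most $2$. Suppose that $\|a_i\|_{\ell_\infty(\Sigma)}\le\eta$, and that each $a_i$ is within $\delta$ of a fixed subspace of $\ell_\infty(\Sigma)$ of dimension at most $n$. Then
$$\|(A_if)_{i\in J}\|_{L_p(\n;\ell_\infty)}\le2\big(n\eta^\theta+(n+1)|J|\delta^\theta\big)\|f\|_p .$$
\end{lemma}

\begin{proof}
Choose $g_i$ in the subspace with $\|a_i-g_i\|_\infty\le\delta$. Among the $g_i$, choose a basis $(g_j)_{j\in J'}$ of their span whose determinant has maximal absolute value. By Cramer's rule, $g_i=\sum_{j\in J'}\beta_{ij}g_j$ with $|\beta_{ij}|\le1$. Write
$$A_i=\sum_{j\in J'}\beta_{ij}A_j+B_i .$$
The symmetric matrix $B_i$ has norm at most $2(n+1)$ on $L_1(\n)$ and $L_\infty(\n)$, and at most $(n+1)\delta$ on $L_2(\n)$. By interpolation, its norm on $L_p(\n)$ is at most $2(n+1)\delta^\theta$. Likewise, each $A_j$ has norm at most $2\eta^\theta$ on $L_p(\n)$. The maximal norm is at most $\sum_{j\in J'}\|A_jf\|_p+\sum_{i\in J}\|B_if\|_p$.
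\end{proof}

We apply this to two kinds of sets of radii. The \emph{ordinary block} at an admissible scale $\tau$ is $I(\tau)\setminus I(R\tau)$. When $\tau=t_{d_0}$ is admissible, the \emph{central block} is $I(R\tau)$, and we assign it the scale $\tau$.

Let $a\ge\tau$ and $\rho_l<4a$, with $0\le l\le d$. Started from $0$ or from $d$, the chain reaches $l$ by time $8a$ with probability at least $1/2$. By \eqref{scale}, $\min(l,d-l)\le272ha/\tau$. Thus
\begin{equation}\label{count}
|\{0,\dots,d\}\setminus I(a)|\le Cha/\tau\qquad(a\ge\tau).
\end{equation}
For the central block, $d\le8h$. Hence every block has at most $h^2$ elements. For $i$ in a block, $S_i$ denotes the operator of Proposition \ref{regular} at the scale of that block.

\begin{lemma}\label{approx}
For each $i$ in a block of scale $\tau$, there are $s_i\in[\tau,16R\tau]$ and $\nu_i\in\{0,d\}$ such that the multiplier $a_i$ of
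$$A_i=S_i-H_{s_i}T_{\nu_i}$$
satisfies $|a_i(\lambda)|\le CR^{-\kappa}$ for high $\lambda$, and $|a_i(\lambda)|\le h^{-1/5}$ for low $\lambda$. In the central block one can take $s_i=R\tau$ and $\nu_i=0$.
\end{lemma}

\begin{proof}
For high $\lambda$, the estimate follows from Proposition \ref{regular} for any $s_i\ge\tau$. Let $\lambda$ be low, and suppose that $r$ and $s$ satisfy
\begin{equation}\label{near}
\E_r(X_s-i)^2\le CRh .
\end{equation}
Since $\E_ru(X_s)=e^{-\lambda s}u_r$, the estimate \eqref{holder} gives
\begin{equation}\label{near2}
|\sigma_i(\lambda)-e^{-\lambda s}u_r|\le CR^7h^{-1/4}\le\tfrac12h^{-1/5}.
\end{equation}

Let $i$ belong to an ordinary block. There is $l$ with $|l-i|\le2\kappa$ and $4\tau\le\rho_l<4R\tau$. Choose $\nu_i\in\{0,d\}$ with $\E_{\nu_i}\zeta_l=\rho_l$. By \eqref{hit} and Markov's inequality,
$$\PP_{\nu_i}(\tau<\zeta_l\le16R\tau)\ge1/2 .$$
Apply Lemma \ref{chain}(ii) with $\zeta=\min(\zeta_l,16R\tau)$, where $\zeta_l$ refers to $X$. The copy $X'$ is independent of $\zeta$. By \eqref{scale}, there is therefore a deterministic $s_i\in[\tau,16R\tau]$ with $\E_{\nu_i}(X'_{s_i}-l)^2\le CRh$. So \eqref{near} holds with $(r,s)=(\nu_i,s_i)$, and \eqref{near2} is the required bound.

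Let $i$ belong to the central block, and put $s=R\tau$. By \eqref{hit}, both $\PP_0(X_s\le i)$ and $\PP_d(X_s\ge i)$ are at least $3/4$. By Lemma \ref{chain}(ii), the variance of $X_s$ is at most $17Rh$ for every starting point. Hence
$$\E_0X_s\le i+C\sqrt{Rh},\qquad\E_dX_s\ge i-C\sqrt{Rh}.$$
Lemma \ref{chain}(iii) now provides $r$ satisfying \eqref{near}. For $\lambda\ne0$, Lemma \ref{spherical}(ii) gives $e^{-\lambda s}\le e^{-R/200}$. We may thus replace $u_r$ by $1$ in \eqref{near2}, at a cost of $2e^{-R/200}\le\frac12h^{-1/5}$. For $\lambda=0$ there is no cost.
\end{proof}

\begin{lemma}\label{dimension}
For each block there is a subspace of $\ell_\infty(\Sigma)$, of dimension at most $R^{16}$, such that every $a_i$ in the block is within $CR^{-\kappa}$ of it.
\end{lemma}

\begin{proof}
By Lemma \ref{approx}, it suffices to approximate on the low eigenvalues and extend by zero.

\emph{Ordinary blocks.} Here $a_i$ is a combination, with coefficients of total size at most $2$, of the function $e^{-s_i\lambda}u_{\nu_i}(\lambda)$ and the functions $u_l(\lambda)$, $|l-i|\le2\kappa$. For large $h_0$,
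$$\sum_{j>R^{15}}\frac{(16R^{14})^j}{j!}\le e^{-R}.$$
Hence $e^{-s_i\lambda}u_{\nu_i}(\lambda)$ is within $e^{-R}$ of the span of the functions $\lambda^j$ and $\lambda^ju_d(\lambda)$, $0\le j\le R^{15}$. By Lemma \ref{spherical}(iii), so is every $u_l$ with $\rho_l<4R\tau$.

Any other $l$ that occurs lies in the interval $\{l:\rho_l\ge4R\tau\}$, within $4\kappa$ of its complement. There are at most $8\kappa$ such radii, and we add their functions $u_l$ to the span. The dimension is at most $2R^{15}+2+8\kappa\le R^{16}$.

\emph{The central block.} Let $\Sigma'$ be the set of low $\lambda$ with $m(\lambda)\le e^R$. It contains $0$. We use the space of functions supported on $\Sigma'$.

Let $\lambda\notin\Sigma'$ be low, and put $s=R\tau$. The matrix $U$ with entries $u(\partial(x,y))^2$ is positive semidefinite by \eqref{gram}, and has unit diagonal. If $\Pi$ is the projection onto constants, then $H_{2s}\le\Pi+e^{-2\lambda_1s}I$. Consequently
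$$\E_0u(X_{2s})^2=\frac{\operatorname{Tr}(UH_{2s})}{|V|}\le\sum_l\pi_lu_l^2+e^{-2\lambda_1s}=\frac1{m(\lambda)}+e^{-2\lambda_1s}\le2e^{-R/100}.$$
Lemma \ref{transfer} gives $|u_l|\le2h^2e^{-R/400}$ whenever $\rho_l\ge4R\tau$. Also $e^{-\lambda s}\le e^{-R/200}$. So $|a_i(\lambda)|\le CR^{-\kappa}$.

It remains to count $\Sigma'$. Let $j$ be a median of $\pi$, and let
$$\mathcal E(g)=\sum_{l<d}\pi_lb_l(g(l+1)-g(l))^2=-\langle Qg,g\rangle_\pi .$$
Expanding in the orthonormal eigenfunctions gives
$$\mathcal R_l:=\sup_{\mathcal E(g)>0}\frac{(g(l)-g(j))^2}{\mathcal E(g)}=\sum_{\lambda\ne0}\frac{m(\lambda)}\lambda\big(u_l(\lambda)-u_j(\lambda)\big)^2 .$$
For $l<j$, the supremum may be restricted to functions equal to $1$ on $[0,l]$ and to $0$ on $[j,d]$. These satisfy $\mathcal E(g)\ge\lambda_1\operatorname{Var}_\pi(g)\ge\frac12\lambda_1\pi([0,l])$. Therefore
$$\mathcal R_l\le\frac{2}{\lambda_1\pi([0,l])}\quad(l<j),\qquad
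\mathcal R_l\le\frac{2}{\lambda_1\pi([l,d])}\quad(l>j).$$
Put $\delta=e^{-R}/(8(d+1))$ and $B=\{l:\pi_l\ge\delta\}$. Comparison with $\int dx/x$ shows that $\sum_{l\in B}\pi_l/\pi([0,l])\le1+\log(1/\delta)$, and likewise with $\pi([l,d])$. Thus
$$\sum_{l\in B}\pi_l\mathcal R_l\le\frac4{\lambda_1}\big(1+\log(1/\delta)\big)\le CR\tau .$$

On the other hand, let $\lambda\in\Sigma'\setminus\{0\}$. Since $\sqrt{m(\lambda)}\,u$ has variance $1$,
$$m(\lambda)\sum_{l\in B}\pi_l(u_l-u_j)^2\ge1-4e^R(d+1)\delta=\frac12 .$$
It follows that $\sum_{\lambda\in\Sigma'\setminus\{0\}}1/\lambda\le CR\tau$. Each term is at least $\tau/R^{13}$. So $|\Sigma'|\le1+CR^{14}\le R^{16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eps=\theta/200$ and $\kappa=\lceil4/(\theta\eps)\rceil$. All constants, including $h_0$, now depend only on $p$. We may assume $f\ge0$. Each $T_i$ is a contraction, so a bounded number of radii can be discarded. In particular, we may assume $d_0\ge h_0$.

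Let $\tau_0,\dots,\tau_{n_0}$ be the admissible scales among $\tau_n=2^{-n}t_{d_0}$. Since $R\ge2$, their ordinary blocks and the central block cover $I(\tau_{n_0})$. We have $\tau_{n_0}<2t_{h_0}$, so \eqref{step} and \eqref{scale} give $h(\tau_{n_0})\le8h_0^2$. By \eqref{count}, only a bounded number of radii are not covered, and we discard them.

Assign each remaining radius to one block containing it. Proposition \ref{regular} gives
$$0\le T_if\le CS_if=C\big(H_{s_i}T_{\nu_i}f+A_if\big).$$
By Theorem \ref{heat}, applied to $f$ and $T_df$, the whole family $(H_{s_i}T_{\nu_i}f)_i$ has maximal norm at most $C_p\|f\|_p$.

On a block $J$ of scale $\tau$, apply Lemma \ref{auerbach} with $n\le R^{16}$, $\eta=h^{-1/5}$, $\delta=CR^{-\kappa}$ and $|J|\le h^2$. Its hypotheses hold by Lemmas \ref{approx} and \ref{dimension}. Since $R^{16}=h^{2\theta/25}$ and $R^{-\kappa\theta}\le h^{-4}$,
$$\|(A_if)_{i\in J}\|_{L_p(\n;\ell_\infty)}\le CR^{16}\big(h^{-\theta/5}+h^{-2}\big)\|f\|_p\le Ch^{-\theta/10}\|f\|_p .$$
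Finally, \eqref{scale} gives
$$\sum_{n\le n_0}h(\tau_n)^{-\theta/10}\le\sum_{n\le n_0}(k\tau_n/12)^{-\theta/20}\le C,$$
because $k\tau_{n_0}\ge1$. Summing over the blocks proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{action}}

We use Calder\'on's transference argument, whose noncommutative form appears in \cite{HLW} and is used in \cite{GX}.

\begin{proof}[Proof of Theorem \ref{action}]
For the first inequality we may assume $x\ge0$. The element $M_0x$ is fixed by the stabilizer $\Omega_0$ of $o$. So $f(go)=\alpha_g(M_0x)$ defines a positive function on $V$, with $\|f\|_p\le|V|^{1/p}\|x\|_p$. Since $\Omega_i\Omega_0=\Omega_i$, we have
$$T_if(go)=\alpha_g(M_ix).$$
Theorem \ref{main} provides $F\in L_p(\n)$ with $T_if\le F$ for all $i$ and $\|F\|_p\le C_p\|f\|_p$. Set
$$a=\frac1{|G|}\sum_{g\in G}\alpha_g^{-1}\big(F(go)\big).$$
Then $M_ix\le a$ for all $i$, and
$$\|a\|_p\le\frac1{|V|}\sum_{y\in V}\|F(y)\|_p\le|V|^{-1/p}\|F\|_p\le C_p\|x\|_p .$$

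For the second inequality, the Kadison--Schwarz inequality gives $(M_ix)^*(M_ix)\le M_i(x^*x)$. Apply the first inequality to $x^*x\in L_{p/2}(\M)$.
\end{proof}

\section{Examples}

The graphs in the first three subsections are distance-regular; see \cite[Chapter 9]{BCN}. Those of valency less than $3$ have diameter at most $2$, so the conclusions hold for them trivially.

\subsection{Hamming graphs}
Take $V=G=\Z_{m+1}^d$ with the Hamming metric. Theorems \ref{main} and \ref{action} recover the inequalities of \cite{HKS,Kr,GKK} and the tracial inequalities of \cite{GX}, with constants independent of $m$ as well as $d$.

\subsection{The rank metric}
Let $V=G$ be the additive group of $d\times n$ matrices over $\F_q$, $d\le n$, with $\partial(g,g')=\operatorname{rank}(g-g')$. Let $\alpha$ be a trace-preserving action of $G$. For prime $q$, examples are given by conjugation with generalized Pauli matrices and by rotations of a quantum torus. For every positive $x\in L_p(\M)$, there is a single $a$ such that
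$$\frac1{|\{g:\operatorname{rank}g=i\}|}\sum_{\operatorname{rank}g=i}\alpha_gx\le a\quad(0\le i\le d),\qquad\|a\|_p\le C_p\|x\|_p .$$
The constant is independent of $d$, $n$ and $q$.

\subsection{Permutations and classical groups}
For the Johnson graph, $G$ is the symmetric group on $n$ letters and $o$ is a subset of size $d\le n/2$. Then $\Omega_i=\{g:|go\setminus o|=i\}$. Theorem \ref{action} applies, for instance, to permutations of the tensor factors of $M_m(\C)^{\otimes n}$.

For the Grassmann and symplectic dual polar graphs, $G$ is $GL_n(\F_q)$ or $Sp_{2d}(\F_q)$. The vertex $o$ is a $d$-dimensional subspace, with $d\le n/2$ in the first case and $o$ Lagrangian in the second. Here $\Omega_i=\{g:\dim(go\cap o)=d-i\}$. For odd $q$, this covers the action of $Sp_{2d}(\F_q)$ on $M_q(\C)^{\otimes d}$ by Clifford unitaries. In all these cases the constant depends only on $p$.

\subsection{Random walks}
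Let $\tmix$ be the first time at which $H_s(o,\cdot)$ is within $1/4$ of the uniform measure in total variation. Belsley \cite{Bel} determined the rate of convergence for many classical families of distance-regular graphs. Our elementary estimates give a general statement.

\begin{prop}
If $k\ge3$ and $d$ exceeds an absolute constant, then $\lambda_1\tmix\ge\frac15\log d$. Consequently, the continuous-time random walks on any sequence of distance-regular graphs with $k\ge3$ and $d\to\infty$ have total variation cutoff.
\end{prop}

\begin{proof}
Take $\tau=t_{d_0}$ and $h=d_0$. There are four disjoint balls of radius $h-1$, so $\pi([0,h-1])\le1/4$. By \eqref{hit}, $\PP_0(X_{\tau/4}<h)\ge3/4$. Thus $\tmix\ge\tau/4$. Put $K=\lambda_1\tmix$. Then $\lambda_1\tau\le4K$, and Lemma \ref{spherical}(ii) gives $K\ge1/800$ and $\tmix\le200K\tau$.

Let $u$ correspond to $\lambda_1$, and let $s\in\{\tmix,2\tmix\}$. By Lemma \ref{chain}(ii), \eqref{scale} and \eqref{holder},
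$$\E_0|u(X_s)-e^{-\lambda_1s}|\le\E|u(X_s)-u(X_s')|\le CKh^{-1/4},$$
with $C$ absolute. The laws of $X_s$ at these two times have common mass at least $1/2$. Hence $e^{-K}-e^{-2K}\le CKh^{-1/4}$, which gives the lower bound.

Ding, Lubetzky and Peres \cite{DLP} proved that continuous-time birth-and-death chains have cutoff from the worst starting point whenever the product of the spectral gap and the mixing time tends to infinity. The distance of $X_s$ to equilibrium is at most that of the walk on the graph, with equality when $X_0=0$. Their theorem therefore gives the second assertion.
\end{proof}

\appendix
\section{Growth of small spheres}

We prove Lemma \ref{growth}. Its first assertion is of the kind underlying Pyber's diameter bound \cite{Py}. We derive it from two known results on distance-regular graphs. The first is Ivanov's bound \cite{Iv} (see \cite[Section 5.9]{BCN}), which we need only in the following weak form.
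\begin{itemize}
\item[(a)] If $2\le i\le j<d$ and $(b_{i-1},c_{i-1})\ne(b_i,c_i)=(b_j,c_j)$, then $j\le2i$.
\end{itemize}
The second consists of two inequalities of Koolen \cite{Ko}.
\begin{itemize}
\item[(b)] If $c_i>c_{i-1}$ and $1\le j<i$, then $c_i\ge c_j+c_{i-j}$.
\item[(c)] If $b_i>b_{i+1}$ and $1\le j\le d-i$, then $b_i\ge c_j+b_{i+j}$.
\end{itemize}

We recall the short proofs of (b) and (c). Consider a regular bipartite graph of positive degree with parts $A,B$. If there is no edge between $A'\subset A$ and $B'\subset B$, then $|A'|+|B'|\le|B|$, because $A'$ has at least $|A'|$ neighbours.

For (b), let $\partial(x,z)=i$. Let $A$ consist of the neighbours of $x$ closer to $z$, and $B$ of the neighbours of $z$ closer to $x$. Join the pairs at distance greater than $i-2$. This graph is regular of degree $c_i-c_{i-1}$. Take $y$ on a geodesic from $x$ to $z$ with $\partial(x,y)=j$, and let $A',B'$ consist of the neighbours of $x$ and $z$, respectively, that are closer to $y$.

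For (c), let $\partial(x,y)=i$. Let $A$ consist of the neighbours of $x$ farther from $y$, and $B$ of the neighbours of $y$ farther from $x$. Join the pairs at distance less than $i+2$. The degree is $b_i-b_{i+1}$. Take $z$ with $\partial(y,z)=j$ and $\partial(x,z)=i+j$. Let $A'$ consist of the neighbours of $x$ farther from $z$, and $B'$ of the neighbours of $y$ closer to $z$.

\begin{proof}[Proof of Lemma \ref{growth}]
We may assume $r\ge1$. Recall that $d\ge7r$, and suppose that $b_r<2c_r$. If $c_i>c_{i-1}$ for some $i\in[2r,5r]$, then (b) and \eqref{mono} give $b_r\ge c_i\ge2c_r$. If $b_i>b_{i+1}$ for such an $i$, then (c) and \eqref{mono} give $b_r\ge b_i\ge c_r+b_{i+r}\ge2c_r$. Both are impossible, so $(b_i,c_i)$ is constant on $[2r,5r]$. By (a), it is constant on $[1,5r]$.

Thus $c_2=c_r=c_1=1$ and $b_1=b_r=1$. Since $c_2=1$, the neighbourhood of a vertex is a disjoint union of cliques. Since $b_1=1$, each clique has $k-1$ vertices. Hence $k-1$ divides $k$, contrary to $k\ge3$.

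For the second assertion, let $B(x)$ be the ball of radius $r$ about $x$, and let $k_r=\pi_r|V|$. For adjacent $x,y$, double counting gives $|B(x)\setminus B(y)|=k_rb_r/k$. The balls about the endpoints of a geodesic of length $2r+1$ are disjoint. Summing along this geodesic gives
$$k_r\le|B(x)|\le(2r+1)k_rb_r/k.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bel} E. D. Belsley, \emph{Rates of convergence of random walk on distance regular graphs}, Probab. Theory Related Fields 112 (1998), 493--533.

\bibitem{Bou} J. Bourgain, \emph{On the $L^p$-bounds for maximal functions associated to convex bodies in $\R^n$}, Israel J. Math. 54 (1986), 257--265.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen and A. Neumaier, \emph{Distance-Regular Graphs}, Springer, 1989.

\bibitem{Car} A. Carbery, \emph{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986), 269--273.

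\bibitem{DKT} E. R. van Dam, J. H. Koolen and H. Tanaka, \emph{Distance-regular graphs}, Electron. J. Combin., Dynamic Survey DS22 (2016).

\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres, \emph{Total variation cutoff in birth-and-death chains}, Probab. Theory Related Fields 146 (2010), 61--85.

\bibitem{GX} L. Gao and B. Xu, \emph{Dimension-free maximal inequalities for noncommutative spherical means over cyclic groups}, arXiv:2511.13449.

\bibitem{Gr} J. Greenblatt, \emph{Dimensionally exponential lower bounds on the $L^p$ norms of the spherical maximal operator for Cartesian powers of finite trees and related graphs}, arXiv:1509.02843.

\bibitem{GKK} J. Greenblatt, A. Kolla and B. Krause, \emph{Dimension-free $L^p$-maximal inequalities in $\Z_{m+1}^N$}, arXiv:1406.7229.

\bibitem{HKS} A. W. Harrow, A. Kolla and L. J. Schulman, \emph{Dimension-free $L_2$ maximal inequality for spherical means in the hypercube}, Theory Comput. 10 (2014), 55--75.

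\bibitem{HLW} G. Hong, B. Liao and S. Wang, \emph{Noncommutative maximal ergodic inequalities associated with doubling conditions}, Duke Math. J. 170 (2021), 205--246.

\bibitem{HWW} G. Hong, S. Wang and X. Wang, \emph{Pointwise convergence of noncommutative Fourier series}, arXiv:1908.00240.

\bibitem{HNW} M. Hormozi, J. Niksi\'nski and B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{Iv} A. A. Ivanov, \emph{Bounding the diameter of a distance-regular graph}, Soviet Math. Dokl. 28 (1983), 149--152.

\bibitem{JS} K. Jin and Q. Su, \emph{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

\bibitem{J} M. Junge, \emph{Doob's inequality for non-commutative martingales}, J. Reine Angew. Math. 549 (2002), 149--190.

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. 20 (2007), 385--439.

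\bibitem{Ko} J. H. Koolen, \emph{On subgraphs in distance-regular graphs}, J. Algebraic Combin. 1 (1992), 353--362.

\bibitem{Kr} B. Krause, \emph{Dimension-free maximal inequalities for spherical means in the hypercube}, arXiv:1309.4466.

\bibitem{Mei} T. Mei, \emph{Operator valued Hardy spaces}, Mem. Amer. Math. Soc. 188 (2007), no. 881.

\bibitem{NT} A. Naor and T. Tao, \emph{Random martingales and localization of maximal inequalities}, J. Funct. Anal. 259 (2010), 731--779.

\bibitem{NS} A. Nevo and E. M. Stein, \emph{A generalization of Birkhoff's pointwise ergodic theorem}, Acta Math. 173 (1994), 135--154.

\bibitem{Py} L. Pyber, \emph{A bound for the diameter of distance-regular graphs}, Combinatorica 19 (1999), 549--553.

\bibitem{St} E. M. Stein, \emph{The development of square functions in the work of A. Zygmund}, Bull. Amer. Math. Soc. 7 (1982), 359--376.

\end{thebibliography}

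\end{document}
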